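\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\uy}{\underline y}
\newcommand{\uz}{\underline z}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Bounded height in holonomic pencils]{Degree bounds for functional relations and bounded height in holonomic pencils}
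\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a bounded height theorem for arbitrary holonomic sequences of rational functions, of the kind proved for power sums by Amoroso, Masser and Zannier. In particular, if an algebraic power series depends on a parameter, then each non-zero coefficient vanishes at only boundedly many parameters of large height. The proof rests on a quantitative principle of global relations for polynomial solutions of differential systems, with explicit constants which do not depend on the degree of the point. This principle also removes three restrictions from Orr's application of the G-functions method to lines in tori.
\end{abstract}

\maketitle

\section{Introduction}

According to the principle of global relations of Bombieri and Andr\'e \cite{Bom81,And89}, a global relation between values of G-functions at a point of large height must be trivial: it is the specialisation of a relation between the functions. Orr \cite{Orr26} made the principle explicit and applied it to logarithms, obtaining height bounds for unlikely intersections with lines in tori. His bounds grow with the degree of the point and do not cover just likely intersections. He suggests that the method cannot avoid these restrictions.

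The restrictions come from the periods of the logarithm. Exponentiating removes the periods, but it replaces finitely many G-functions by infinitely many rational functions. For rational functions the principle is of no use, because their relations are trivial in any case.

We show that the method still gives information in this situation. It bounds the \emph{degree} of the functional relation, uniformly in the functions. Our main application is a height inequality for all holonomic sequences of rational functions, whether or not they come from an algebraic group.

\subsection{Degree bound for functional relations}

Let $h$ be the absolute logarithmic Weil height. For a non-zero tuple $F$ of polynomials or algebraic numbers, let $h_1(F)$ be the projective height of its coefficients, using $\ell^1$-norms at the archimedean places. A \textbf{functional relation} for a column $\uy\in\Qbar(X)^r$ is a row $B\in\Qbar[X]^r$ with $B\uy=0$.

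\begin{theorem}\label{lifting}
Let $r\geq2$ and $s\geq1$. Let $\uy\in\Qbar[X]^r$ be a non-zero solution of $q\uy'=A\uy$, where $q\in\Qbar[X]$ and $A\in\mathrm M_r(\Qbar[X])$ have degree at most $s$, and $q(0)\neq0$. Let $\xi\in\Qbar$ satisfy
\[ h(\xi)\geq\theta:=h_1(q)+2\log\bigl(4r(s+1)\bigr)+1. \]
Then every non-zero row $\ell\in\Qbar^r$ with $\ell\,\uy(\xi)=0$ is equal to $B(\xi)$ for a functional relation $B$ of degree at most
\begin{equation}\label{eq:bound}
4r(r-1)(s+1)\Bigl(3r^2+\frac{3r\,h_1(\uy)+h_1(\ell)}{h(\xi)}\Bigr).
\end{equation}
\end{theorem}

The obvious bound is $\deg\uy$. In applications $h_1(\uy)$ and $h_1(\ell)$ are $O(\deg\uy)$, so \eqref{eq:bound} saves a factor of order $h(\xi)$. Neither the degree of a number field nor the height of $A$ appears, and the system need not be a G-operator.

\subsection{Application to holonomic sequences}

\begin{definition}
A sequence $(a_n)$ in $\Qbar(X)$, or in a finite extension of $\Qbar(X)$, is \textbf{holonomic} if for all large $n$ it satisfies a differential equation and a recurrence
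\[ \sum_{i=0}^I p_i(n,X)\frac{d^i a_n}{dX^i}=0,\qquad \sum_{j=0}^J\tilde p_j(n,X)\,a_{n+j}=0, \]
where the $p_i$ and $\tilde p_j$ are fixed polynomials over $\Qbar$ with $p_I\tilde p_J\neq0$.
\end{definition}

Examples include power sums $f_1^n+\dotsb+f_r^n$, partial sums of a G-function, the classical orthogonal polynomials, and the coefficients of any D-finite series $\sum a_n(X)Z^n$. Sums and products of holonomic sequences are holonomic.

For a rational function $a=u/w$ in lowest terms, put $\deg a=\max\{\deg u,\deg w\}$ and $\hgt(a)=h_1(u,w)$.

\begin{theorem}\label{holonomic}
Let $(a_n)$ be a holonomic sequence in $\Qbar(X)$. There is a constant $c$ such that, for every $n\geq1$ with $\deg a_n>c$, the inequality
\begin{equation}\label{eq:main}
h(\xi)\leq c\Bigl(1+\frac{\hgt(a_n)+h(a_n(\xi))}{n}\Bigr)
\end{equation}
holds for all $\xi\in\Qbar$ with at most $c$ exceptions.
\end{theorem}

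For a general rational function $a$, a zero can have height as large as $\hgt(a)$. Theorem~\ref{holonomic} gains a factor of $n$. When $\hgt(a_n)=O(n)$, as for partial sums of G-functions, it gives bounded height for the zeros. Here is such a statement over an arbitrary curve.

\begin{corollary}\label{algebraic}
Let $C$ be a smooth projective irreducible curve over $\Qbar$, with a Weil height $h_C$. Let $f=\sum_{n\geq0}a_nZ^n\in\Qbar(C)[\![Z]\!]$ be algebraic over $\Qbar(C)(Z)$. There is a constant $c$ such that each non-zero $a_n$ vanishes at no more than $c$ points $P\in C(\Qbar)$ with $h_C(P)>c$.
\end{corollary}

\begin{remark}\label{examples}
The form of these statements is forced by the following examples.
\begin{enumerate}
\item Exceptions must be allowed. The sequence $(X-n)X^n$ has a rational generating function and a zero of height $\log n$. Theorem~\ref{exceptions} describes how exceptional zeros arise.
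\item The term $\hgt(a_n)/n$ is needed, as $X^n-n!$ shows.
\item Differential equations of bounded order and degree are not enough. With $k=\lfloor\sqrt n\rfloor$, the polynomial $(X^k-2^n)(X^n+1)$ satisfies an Euler equation of order~$4$, and has $k$ zeros of height at least $\sqrt n\log2$.
\end{enumerate}
\end{remark}

\subsection{Application to lines in tori}

The simplest case of Theorem~\ref{lifting} gives the following explicit bound.

\begin{theorem}\label{tori}
Let $g\geq2$. Let $a_1,\dotsc,a_g\in\Qbar^\times$ be distinct, let $c_1,\dotsc,c_g\in\Qbar^\times$, and put $H=\sum_i\bigl(h(a_i)+h(c_i)\bigr)$. If $\xi\in\Qbar$ and the point $\bigl(c_1(1+a_1\xi),\dotsc,c_g(1+a_g\xi)\bigr)$ lies in a proper algebraic subgroup of $\GG_m^g$, then
\[ h(\xi)\leq48(g+1)(H+1). \]
\end{theorem}

\subsection{Previous results}

Bounded height for the intersection of a curve with the proper subgroups of a torus is due to Bombieri, Masser and Zannier \cite{BMZ99}. Habegger \cite{Hab17} made it explicit. Silverman's specialisation theorem \cite{Sil83} is an earlier analogue for abelian schemes.

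\subsubsection{Comparison with \cite{AMZ17}}
Following an example of Beukers \cite{Beu97}, Amoroso, Masser and Zannier \cite{AMZ17} proved bounded height for the zeros of non-degenerate power sums of functions on a curve, and more generally for specialisations of constant-free finitely generated subgroups of a torus. This is the closest earlier work known to us. Power sums correspond to rational $f$ in Corollary~\ref{algebraic}, and to diagonal $A$ in Theorem~\ref{lifting}. Their argument uses the explicit form of the derivatives of a power, for which there is no counterpart in a general differential system. Their theorem allows several independent exponents, whereas Theorem~\ref{holonomic} has a single index.

\subsubsection{Comparison with \cite{Orr26}}
Theorem~\ref{tori} is free of restrictions (1)--(3) of \cite[\S1.3.1]{Orr26}. The bound does not involve $[\QQ(\xi):\QQ]$, subgroups of codimension~$1$ are allowed, and the line need not contain a torsion point. For $g=3$ and $c_i=1$ it reads $192(H+1)$. The bound of \cite[Cor.~1.3]{Orr26}, for codimension~$2$, is $2708(H+1)$ in the most favourable cases and otherwise grows faster than the cube of the degree.

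\subsubsection{Relation to the Zilber--Pink conjecture}
A different strengthening of the principle of global relations, in which the relations vary with the place, has recently given cases of the Zilber--Pink conjecture \cite{OAI26,Pap26}. Those height bounds are polynomial in the degree of the point, and we do not use them. Our method needs a \emph{linear} differential equation. It does not reach Habegger's weakly bounded height conjecture \cite{Hab10}, or the analogue of \cite{AMZ17} for non-constant abelian schemes.

\subsubsection{Sources of the method}
We differentiate Pad\'e approximants of the second kind using the differential system, as D.~and G.~Chudnovsky did for G-functions \cite{CC85}; see also \cite[VI]{And89}. For a polynomial solution, these approximants create gaps to which Lenstra's gap principle \cite{Len99} applies. Shidlovsky's lemma is replaced by a bound for the height of a Wronskian, as in Thue's method. The formulation of Theorem~\ref{lifting} as a lifting statement is modelled on Beukers' theorem for E-functions \cite{Beu06}.

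\section{Definitions: heights, subspaces and differential operators}

\subsection{Heights}

Absolute values on a number field $K$ extend the usual ones on $\QQ$. As in \cite{Orr26}, $\sum_v'$ denotes the sum over the places of $K$ with weights $[K_v:\QQ_v]/[K:\QQ]$.

Let $F$ be a polynomial, or a vector of polynomials, over $K$. For archimedean $v$, let $\norm F_v$ be the sum of the absolute values of all its coefficients. For other $v$, let it be their maximum. These norms are submultiplicative. For $F\neq0$ put
\[ h_1(F)={\sum_v}'\log\norm F_v. \]
This is non-negative, independent of $K$, and unchanged by scaling $F$. The degree of a vector is the largest degree of its entries, and its order at a point is their smallest order. A polynomial vector is \textbf{primitive} if its entries have no common zero.

\begin{lemma}\label{mahler}
Let $f\in\Qbar[X]$ and $F\in\Qbar[X]^r$ be non-zero. Then:
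\begin{enumerate}[(a)]
\item $\sum_{\alpha\in\Qbar}\ord_\alpha(f)\,h(\alpha)\leq h_1(f)$;
\item $h_1(F)\leq h_1(fF)+\deg(F)\log2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_v(f)$ be the Mahler measure if $v$ is archimedean, and $\norm f_v$ otherwise. It is multiplicative, and $\sum_v'\log M_v(f)$ is the left side of~(a), so is non-negative. Both claims follow from the archimedean inequalities $M_v(u)\leq\norm u_v\leq2^{\deg u}M_v(u)$.
\end{proof}

We use Zhang's absolute Siegel lemma (\cite[Thm.~5.2]{Zha95}; see \cite[Lemme~4.7]{DP99}). Let $h_2$ be the projective height with $\ell^2$-norms at the archimedean places, extended to subspaces by Pl\"ucker coordinates. The lemma states that, for every $\varepsilon>0$, a subspace $V\subset\Qbar^T$ of dimension $d\geq1$ contains a vector $x\neq0$ with
\[ h_2(x)\leq h_2(V)/d+\tfrac12\log d+\varepsilon. \]

\begin{lemma}\label{siegel}
Consider at most $T/2$ linear forms on $\Qbar^T$, not all zero. If the non-zero ones have $h_1\leq\eta$, then the forms have a common zero $x\neq0$ with $h_1(x)\leq\eta+\log T$.
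\end{lemma}

\begin{proof}
The common kernel $V$ has dimension $d$ with $T/2\leq d<T$. Duality and Hadamard's inequality give $h_2(V)\leq(T-d)\eta\leq d\eta$. Now use Zhang's lemma and $h_1\leq h_2+\frac12\log T$.
\end{proof}

\subsection{Subspaces}\label{subspaces}

Let $N$ be a $\Qbar(X)$-subspace of the rows or columns of length $r$. Its \textbf{degree} is the degree of a primitive vector of Pl\"ucker coordinates. Its \textbf{fibre} at $\alpha\in\Qbar$ is
\[ N(\alpha)=\{P(\alpha):P\in N\cap\Qbar[X]^r\}. \]
We write $N^\perp$ for its annihilator. The following facts are standard; see \cite{For75}.
\begin{enumerate}
\item The module $N\cap\Qbar[X]^r$ is a direct summand of $\Qbar[X]^r$. Hence $\dim N(\alpha)=\dim N$ and $N^\perp(\alpha)=N(\alpha)^\perp$.
\item We have $\deg N^\perp=\deg N\leq\sum\deg P_i$ whenever the $P_i$ are polynomial vectors forming a basis of $N$.
\item The module $N\cap\Qbar[X]^r$ has a basis whose degrees add up to $\deg N$. Hence every element of $N(\alpha)$ is the value at $\alpha$ of a polynomial vector in $N$ of degree at most $\deg N$.
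\end{enumerate}

\subsection{Differential operators}

Let $\Gamma\in\mathrm M_r(\Qbar(X))$. We let $\Lambda=d/dX-\Gamma$ act on columns, and put $\partial B=B'+B\Gamma$ for rows. A subspace is \textbf{stable} if it is preserved by $\Lambda$ or by $\partial$ respectively. Since $(BP)'=(\partial B)P+B\,\Lambda P$, the annihilator of a stable subspace is stable.

A point $\alpha\in\Qbar$ is \textbf{ordinary} if it is not a pole of $\Gamma$. There is then a unique $U_\alpha\in\GL_r(\Qbar[\![X-\alpha]\!])$ with $U_\alpha'=\Gamma U_\alpha$ and $U_\alpha(\alpha)=I$. It satisfies $\Lambda(U_\alpha w)=U_\alpha w'$. Every solution of $\Lambda\uy=0$ in Laurent series is therefore $U_\alpha$ times a constant vector. In particular, a non-zero rational solution is regular and non-zero at every ordinary point.

\begin{lemma}\label{constant}
Let $N$ be a stable space of columns and let $\alpha$ be ordinary. Then $U_\alpha^{-1}N$ and $N(\alpha)$ span the same subspace of $\Qbar(\!(X-\alpha)\!)^r$.
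\end{lemma}

\begin{proof}
The span of $U_\alpha^{-1}N$ is preserved by $d/dX$. The derivative of a vector in its reduced echelon basis has zeros in all pivot positions, so is zero. Thus the span is generated by a subspace $N_0\subset\Qbar^r$ of dimension $\dim N$. If $P\in N\cap\Qbar[X]^r$, then all Taylor coefficients of $U_\alpha^{-1}P$ lie in $N_0$. Hence $N(\alpha)\subset N_0$, and the dimensions agree.
\end{proof}

\section{Explicit degree bounds for functional relations}

\subsection{Statements}

We prove a more precise form of Theorem~\ref{lifting}. It implies that theorem by fact~(3) of section~\ref{subspaces}. The stability of $\cR$ will be essential in section~\ref{sec:holonomic}.

\begin{theorem}\label{stable-lifting}
In the setting of Theorem~\ref{lifting}, let $\Gamma=A/q$. There is a stable space of rows $\cR$, of degree at most \eqref{eq:bound}, such that $\cR\uy=0$ and $\ell\in\cR(\xi)$.
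\end{theorem}

For a single polynomial, we obtain a bound for all the zeros.

\begin{corollary}\label{scalar}
Let $y\in\Qbar[X]$ have degree $n$ and satisfy $p_ry^{(r)}+\dotsb+p_0y=0$, where $r\geq2$, the $p_i$ are polynomials of degree at most $s$, $s\geq1$ and $p_r(0)\neq0$. Let $\mu\geq24r^4(s+1)$. Suppose that $y$ satisfies no non-zero homogeneous linear differential equation of order less than $r$ with polynomial coefficients of degree less than $\mu$. Then, with $\theta$ defined using $q=p_r$, every zero $\xi$ of $y$ satisfies
\[ h(\xi)\leq\max\Bigl\{\theta,\;24r^3(s+1)\frac{h_1(y)+r\log(n+1)}{\mu}\Bigr\}. \]
\end{corollary}

\begin{proof}
Take $\uy=(y,\dotsc,y^{(r-1)})^t$ and $\ell=(1,0,\dotsc,0)$. Then $h_1(\uy)\leq h_1(y)+r\log(n+1)$. If $h(\xi)\geq\theta$, Theorem~\ref{lifting} gives $\mu\leq\frac12\mu+12r^3(s+1)h_1(\uy)/h(\xi)$.
\end{proof}

When $r=2$, the hypothesis on equations of lower order holds as soon as $y$ has $\mu$ distinct zeros, because these are poles of $y'/y$.

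\subsection{The gap principle}

The following lemma is a form of the main observation of \cite{Len99}.

\begin{lemma}\label{gap}
Let $F=F_1+F_2$ be a non-zero polynomial, where $\deg F_1\leq a$ and $\ord_0F_2\geq a+\gamma$ with $\gamma\geq1$. If $F(\xi)=0$ and $\gamma\,h(\xi)>h_1(F)$, then $F_1(\xi)=0$.
\end{lemma}

\begin{proof}
The hypothesis forces $\xi\neq0$. Put $\beta=\xi^{-a}F_1(\xi)=-\xi^{-a}F_2(\xi)$. The first expression gives $\abs\beta_v\leq\norm F_v$ when $\abs\xi_v\geq1$. The second gives $\abs\beta_v\leq\norm F_v\abs\xi_v^\gamma$ when $\abs\xi_v<1$. If $\beta\neq0$, the product formula yields $0\leq h_1(F)-\gamma\,h(\xi)$.
\end{proof}

\subsection{Proof of Theorem~\ref{stable-lifting}}

Since $h(\xi)>h_1(q)$, Lemma~\ref{mahler}(a) shows that $q(\xi)\neq0$. Thus $0$ and $\xi$ are ordinary points. Write $\eta=h_1(\uy)$ and $\kappa=4r(s+1)$, and set
\[ M=\Bigl\lfloor3r^2+\frac{3r\eta+h_1(\ell)}{h(\xi)}\Bigr\rfloor,\qquad G=2(s+1)M,\qquad T=2rG=\kappa M. \]

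\subsubsection{Construction of the approximants}

We look for $Q\in\Qbar[X]$ of degree less than $T$ such that the coefficients of $X^{T-G},\dotsc,X^{T-1}$ in $Q\uy$ vanish. These are $rG=T/2$ linear conditions. They are not all zero, because $\uy(0)\neq0$. The coefficients of each condition form a subfamily of the coefficients of $\uy$, together with zeros, so each non-zero condition has $h_1\leq\eta$. Lemma~\ref{siegel} gives $Q\neq0$ with $h_1(Q)\leq\eta+\log T$ and
\begin{equation}\label{eq:pade}
Q\uy=P+R,\qquad\deg P<T-G,\qquad\ord_0R\geq T.
\end{equation}

For $m\geq0$ put $P_m=q^m\Lambda^mP/m!$ and $R_m=q^m\Lambda^mR/m!$. The identity
\[ q^{m+1}\Lambda^{m+1}=\Bigl(q\frac d{dX}-A-mq'\Bigr)q^m\Lambda^m \]
shows that these are polynomial vectors with
\begin{equation}\label{eq:degrees}
\deg P_m<T-G+ms,\qquad\ord_0R_m\geq T-m.
\end{equation}
Since $\Lambda\uy=0$, we also have
\begin{equation}\label{eq:derived}
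P_m+R_m=q^m\,\frac{Q^{(m)}}{m!}\,\uy.
\end{equation}
For $m\leq M$, the two bounds in \eqref{eq:degrees} differ by $G-m(s+1)\geq2M$. So $P_m$ is a truncation of the right side of \eqref{eq:derived}. This is what allows us to bound its coefficients without reference to $A$. Namely, $\norm{P_m}_v\leq\norm{P_m+R_m}_v\leq b_{m,v}$, where
\[ b_{m,v}=\norm q_v^m\norm Q_v\norm\uy_v\cdot\begin{cases}\binom Tm&\text{if $v$ is archimedean,}\\1&\text{otherwise.}\end{cases} \]
These numbers satisfy
\begin{equation}\label{eq:sizes}
{\sum_v}'\log b_{m,v}\leq2\eta+m\,h_1(q)+\log\tbinom Tm+\log T.
\end{equation}

\subsubsection{Vanishing at $\xi$}

We claim that
\begin{equation}\label{eq:vanishing}
\ell P_m(\xi)=0\qquad(0\leq m\leq M).
\end{equation}
By \eqref{eq:derived}, the polynomial $F=\ell P_m+\ell R_m$ vanishes at $\xi$. If $F=0$, then its truncation $\ell P_m$ is zero. Otherwise, use $\binom Tm\leq\binom TM\leq(e\kappa)^M$ and $T\leq\kappa^M$ in \eqref{eq:sizes} to get
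\[ h_1(F)\leq h_1(\ell)+2\eta+M\theta<2M\,h(\xi). \]
Lemma~\ref{gap} with $\gamma=2M$ proves the claim.

\subsubsection{The span of the approximants}

Let $N$ be the $\Qbar(X)$-span of all the $P_m$, and let $\rho=\dim N$. This is the smallest stable space containing $P$, and $P_0,\dotsc,P_{\rho-1}$ is a basis of it.

We show that $\uy\in N$. Since $\uy=U_0\,\uy(0)$, equation \eqref{eq:pade} gives
\[ U_0^{-1}P\equiv Q\cdot\uy(0)\pmod{X^T}. \]
By Lemma~\ref{constant}, every coefficient of the left side lies in $N(0)$. As $Q$ is non-zero of degree less than $T$, we get $\uy(0)\in N(0)$. By the same lemma, $\uy$ lies in the $\Qbar(\!(X)\!)$-span of $N$. Since $\uy$ is rational, it lies in $N$. In particular $\rho\geq1$.

\subsubsection{Zero estimate}

We show that $\ell$ vanishes on $N(\xi)$. Suppose that it does not.

Put $w=U_\xi^{-1}P$. By Lemma~\ref{constant}, this is a power series in $X-\xi$ with coefficients in $N(\xi)$, and $P_m=q^mU_\xi w^{(m)}/m!$. By \eqref{eq:vanishing}, the series $\ell w$ has order at least $M+1$. Choose linear coordinates on the $\rho$-dimensional space $N(\xi)$, the first of which is $\ell$. In these coordinates, $w\wedge w'\wedge\dotsb\wedge w^{(\rho-1)}$ is a Wronskian determinant whose first row has order at least $M+1-(\rho-1)$. Therefore $P_0\wedge\dotsb\wedge P_{\rho-1}$ has order at least $M-r+2$ at $\xi$.

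Let $\Delta$ be a non-zero coordinate of this exterior product. Lemma~\ref{mahler}(a) gives
\begin{equation}\label{eq:lower}
(M-r+2)\,h(\xi)\leq h_1(\Delta).
\end{equation}
On the other hand, $\norm\Delta_v\leq\prod_{m<\rho}b_{m,v}$. Using $\binom Tm\leq T^m$ in \eqref{eq:sizes}, we obtain
\[ h_1(\Delta)\leq2r\eta+\tbinom r2h_1(q)+\tbinom{r+1}2\log T\leq2r\eta+\tfrac12r^2\theta+r^2\log M. \]
Now $r^2\log M\leq M+2r^2\log r\leq M+r^2\theta$ and $h(\xi)\geq\theta>6$. Hence
\[ h_1(\Delta)\leq2r\eta+\bigl(\tfrac32r^2+\tfrac16M\bigr)h(\xi). \]
Together with \eqref{eq:lower}, this gives $\frac56M<2r^2+2r\eta/h(\xi)$. That is impossible, because $M>3r^2-1+3r\eta/h(\xi)$ and $r\geq2$.

\subsubsection{Conclusion}

Let $\cR=N^\perp$. It is stable, it annihilates $\uy$, and $\ell\in N(\xi)^\perp=\cR(\xi)$. Since $\ell\neq0$, we have $\rho\leq r-1$. By \eqref{eq:degrees},
\[ \deg\cR=\deg N\leq\sum_{m<\rho}\deg P_m\leq(r-1)T=4r(r-1)(s+1)M. \]
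This is at most \eqref{eq:bound}. \qed

\section{Application to holonomic sequences}\label{sec:holonomic}

Two further facts are needed to deduce Theorem~\ref{holonomic}. First, a holonomic sequence satisfies a differential system whose denominator $q$ does not depend on $n$, so that the threshold $\theta$ is constant. Second, a stable subspace whose degree is a small fraction of $n$ in fact has bounded degree. Both facts come from the recurrence. In this section, implied constants depend on the sequence and on choices made once for it, but never on $n$ or $\xi$.

\subsection{Set-up}

Let $k=\Qbar(\nu)$, where $\nu$ is an indeterminate. Let $\cS$ be the ring of sequences in $\Qbar(X)$, or in a fixed finite extension, modulo the sequences which are eventually zero. The substitution $\nu=n$ embeds $k(X)$ in $\cS$. A subscript $n$ denotes the $n$-th term, which is meaningful for large $n$.

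The ring $\cS$ carries the derivation $\partial=d/dX$ and the shift automorphism $\tau$, defined by $(\tau a)_n=a_{n+1}$. They commute, and $\tau\nu=\nu+1$. A \textbf{$(\partial,\tau)$-space} is a finite-dimensional $k(X)$-subspace of $\cS$ preserved by both. On such a space, $\tau$ is injective and semilinear over an automorphism of $k(X)$, so it is bijective.

\begin{lemma}\label{basic}
A sequence is holonomic if and only if it lies in a $(\partial,\tau)$-space. In particular, sums and products of holonomic sequences are holonomic. A holonomic sequence in $\Qbar(X)$ satisfies $\deg a_n=O(n)$.
\end{lemma}

\begin{proof}
If $a$ is holonomic, the span of the $\partial^i\tau^ja$ with $i<I$ and $j<J$ is a $(\partial,\tau)$-space containing $a$. Conversely, if $a$ lies in such a space, then the $\partial^ia$ are linearly dependent, and so are the $\tau^ja$. The sum of two $(\partial,\tau)$-spaces, and the span of their products, are again $(\partial,\tau)$-spaces.

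By the recurrence, the projective point $(1:a_{n+1}:\dotsb:a_{n+J})$ is the image of $(1:a_n:\dotsb:a_{n+J-1})$ under a matrix of polynomials of bounded degree. This proves the last claim.
\end{proof}

\subsection{Singularities}

Let $\cV$ be a $(\partial,\tau)$-space. Let $\cV_0\subset\cV$ be a subspace of dimension $r\geq1$ which is preserved by $\partial$.

\begin{lemma}\label{singularities}
There are a basis $\uy=(y_1,\dotsc,y_r)^t$ of $\cV_0$, a matrix $A\in\mathrm M_r(k[X])$ and a non-zero $q\in\Qbar[X]$ such that $q\,\partial\uy=A\uy$.
\end{lemma}

\begin{proof}
Call a maximal ideal $\mathfrak p$ of $k[X]$ \emph{constant} if it is $(X-\alpha)$ for some $\alpha\in\Qbar$. If $\tau^j\mathfrak p=\mathfrak p$ with $j\geq1$, then the coefficients of the monic generator of $\mathfrak p$ are periodic rational functions of $\nu$. They therefore lie in $\Qbar$, and $\mathfrak p$ is constant. So every non-constant $\mathfrak p$ has an infinite orbit under $\tau$.

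Let $\mathcal L$ be the $k[X]$-span of a basis of $\cV$. For all but finitely many $\mathfrak p$, the localisation $\mathcal L_{\mathfrak p}$ is preserved by $\partial$. Suppose that $\mathfrak p$ is a non-constant exception. Choose $j$ such that $\mathfrak q=\tau^{-j}\mathfrak p$ is not an exception. Then $\tau^j\mathcal L_{\mathfrak q}$ is a $k[X]_{\mathfrak p}$-lattice in $\cV$ which is preserved by $\partial$.

A lattice over a principal ideal domain can be modified arbitrarily at finitely many primes. Hence there is a $k[X]$-lattice $\mathcal L'\subset\cV$ whose localisation at every non-constant $\mathfrak p$ is preserved by $\partial$. Let $\uy$ be a $k[X]$-basis of $\mathcal L'\cap\cV_0$. The matrix of $\partial$ in this basis has poles only at constant primes.
\end{proof}

Fix such $\uy$, $A$ and $q$, and let $s\geq1$ bound the degrees in $X$ of $A$ and $q$. For large $n$ we have $q\uy_n'=A_n\uy_n$. Put $\Gamma_n=A_n/q$.

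\subsection{Degrees of stable subspaces}

The idea of the next lemma is that the degree of a stable subspace is a sum of local exponents, and the recurrence forces such a sum to be an affine function of $n$. We use an ultraproduct so that irregular singularities need no separate treatment.

\begin{lemma}\label{dichotomy}
There are $\varepsilon>0$ and $c_1$ such that, for $n\geq c_1$, every space of rows which is stable for $\Gamma_n$ and has degree at most $\varepsilon n$ has degree at most $c_1$.
\end{lemma}

\begin{proof}
Suppose not. Then there are integers $n_i\to\infty$ and spaces $\cR_i$, stable for $\Gamma_{n_i}$, whose degrees $D_i$ satisfy
\begin{equation}\label{eq:intermediate}
D_i\to\infty,\qquad D_i/n_i\to0.
\end{equation}
We may assume that they all have the same dimension $\rho$. Let $w_i$ be a primitive Pl\"ucker vector of $\cR_i$. Let $A^{[\rho]}$ be the matrix by which $A$ acts, as a derivation, on the $\rho$-th exterior power. Stability gives $\phi_i\in\Qbar(X)$ with
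\begin{equation}\label{eq:eigen}
qw_i'+w_iA_{n_i}^{[\rho]}=q\phi_iw_i.
\end{equation}
Since $w_i$ is primitive, $q\phi_i$ is a polynomial. Comparing degrees shows that $\deg(q\phi_i)\leq s$.

Let $k^*$ be the ultrapower of $\Qbar$ with respect to a non-principal ultrafilter on the indices $i$. It is algebraically closed. The class of $(n_i)$ is transcendental over $\Qbar$, so we may identify it with $\nu$ and regard $k$ as a subfield of $k^*$. Let $D\in k^*$ be the class of $(D_i)$. Define $\phi\in k^*(X)$ by letting the coefficients of $q\phi$ be the classes of the coefficients of the $q\phi_i$.

Let $\alpha$ be a root of $q$ or $\infty$, with local parameter $t=X-\alpha$ or $t=1/X$ respectively. Consider the differential module
\[ W_\alpha=\Bigl(\bigwedge\nolimits^{\!\rho}\cV\Bigr)\otimes_{k(X)}k^*(\!(t)\!). \]
Let $E_\alpha\subset k^*/\ZZ$ be the set of residues $\res_\alpha(\psi\,dX)$, where $\psi\in k^*(\!(t)\!)$ is such that $\partial w=\psi w$ for some non-zero $w\in W_\alpha$. This set has two properties.
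\begin{enumerate}[(i)]
\item It is finite. By the Jordan--H\"older theorem, the submodules of $W_\alpha$ of rank one fall into finitely many isomorphism classes. Within one class, $\psi$ changes only by a logarithmic derivative, whose residue is an integer.
\item It is preserved by every automorphism $\gamma$ of $k^*/\Qbar$ with $\gamma\nu=\nu+j$ for some $j\in\ZZ$. Indeed, let $\gamma$ act on the coefficients of Laurent series. Then $\tau^j\otimes\gamma$ is a semilinear bijection of $W_\alpha$ which commutes with $\partial$.
\end{enumerate}

If $\alpha$ is finite, expand the $w_i$ in powers of $t$ and take the class of each coefficient. The resulting series $w$ has non-zero constant term, because the $w_i$ are primitive. Each coefficient of \eqref{eq:eigen} involves a number of terms bounded independently of $i$, so \eqref{eq:eigen} passes to the ultrapower. Using the basis $\uy$ to regard $w$ as an element of $W_\alpha$, we get $\partial w=\phi w$. Thus $\res_\alpha(\phi\,dX)\in E_\alpha$.

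At $\infty$, apply the same argument to $X^{-D_i}w_i$, which is a polynomial in $t$ with non-zero constant term. This replaces $\phi$ by $\phi-D/X$, so $\res_\infty(\phi\,dX)+D\in E_\infty$. By the residue theorem, the class of $D$ lies in the finite set $\sum_\alpha E_\alpha$. It therefore has a finite orbit in $k^*/\ZZ$ under the automorphisms in~(ii).

It follows that $D$ is algebraic over $k$. Otherwise, automorphisms of $k^*/k$ would send $D$ to $D+\beta$ for every $\beta\in\Qbar$. Now choose an automorphism $\gamma$ with $\gamma\nu=\nu+1$. There are integers $j\geq1$ and $m$ with $\gamma^jD=D+m$. The element $\beta=D-(m/j)\nu$ is algebraic over $k$ and fixed by $\gamma^j$. The coefficients of its minimal polynomial are then periodic in $\nu$, so $\beta\in\Qbar$. Hence $D_i=(m/j)n_i+\beta$ for infinitely many $i$. This contradicts \eqref{eq:intermediate}.
\end{proof}

\subsection{Functional relations of bounded degree}

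Let $a$ be a holonomic sequence in $\Qbar(X)$ which is not eventually zero. Let $\cV$ be a $(\partial,\tau)$-space containing $1$ and $a$. Let $\cV_0$ be the span of the $\partial^ia$, or the span of these together with $1$; we need both cases. Choose $\uy$, $A$ and $q$ as in Lemma~\ref{singularities}.

\begin{proposition}\label{bounded-lifting}
There is a constant $c_0$ with the following property. Suppose that $n\geq c_0$, $\uy_n\neq0$ and $q(\xi)\neq0$. If $\ell\neq0$ satisfies $\ell\,\uy_n(\xi)=0$ and
\begin{equation}\label{eq:large}
h(\xi)>c_0\Bigl(1+\frac{\hgt(a_n)+h_1(\ell)}n\Bigr),
\end{equation}
then $\ell=B(\xi)$ for a functional relation $B$ for $\uy_n$ of degree at most $c_0$.
\end{proposition}

\begin{proof}
Since $\uy_n(\xi)\neq0$, the existence of $\ell$ forces $r\geq2$. Let $\uz=f\uy_n$ be a primitive polynomial vector, where $f\in\Qbar(X)^\times$. The vector $\uy_n$ is regular and non-zero away from the roots of $q$, so the same is true of $f$. Therefore $qf'/f$ is a polynomial of degree at most $s$, and
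\[ q\uz'=\bigl(A_n+(qf'/f)I\bigr)\uz,\qquad\ell\,\uz(\xi)=0. \]
This system has the same stable subspaces as $\Gamma_n$.

To estimate $\uz$, write $a_n=u/w$ in lowest terms. The $y_i$ are fixed $k(X)$-linear combinations of $1,a,\dotsc,\partial^{r-1}a$. Multiply $\uy_n$ by $w^r$ and by a fixed common denominator. The entries of the result are homogeneous of degree $r$ in $u$, $w$ and their first $r-1$ derivatives, with coefficients which are fixed polynomials in $n$ and $X$. Since $\deg a_n=O(n)$, this polynomial vector has degree $O(n)$ and $h_1\leq r\hgt(a_n)+O(\log n)$. It is a polynomial multiple of $\uz$, so Lemma~\ref{mahler}(b) gives
\[ \deg\uz=O(n),\qquad h_1(\uz)=O\bigl(n+\hgt(a_n)\bigr). \]

Translate $X$ by a fixed integer to arrange that $q(0)\neq0$. This preserves the two estimates and the degrees of subspaces, and changes $h(\xi)$ by $O(1)$. If $c_0$ is large, Theorem~\ref{stable-lifting} applies. It gives a stable space $\cR$ with $\cR\uy_n=0$ and $\ell\in\cR(\xi)$, and by \eqref{eq:large},
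\[ \deg\cR=O\Bigl(1+\frac{n+\hgt(a_n)+h_1(\ell)}{h(\xi)}\Bigr)=O(n/c_0). \]
The implied constant does not depend on $c_0$. For large $c_0$, Lemma~\ref{dichotomy} therefore gives $\deg\cR\leq c_1\leq c_0$. We conclude by fact~(3) of section~\ref{subspaces}.
\end{proof}

\subsection{Proof of Theorem~\ref{holonomic}}

We may assume that $a$ is not eventually zero. By enlarging $c$, we may disregard finitely many $n$. Take $\cV_0$ to contain $1$. There are rows $\lambda,\lambda^*\in\Qbar[\nu,X]^r$ and a non-zero $p\in\Qbar[\nu,X]$ with
\[ \lambda\uy=p\,a,\qquad\lambda^*\uy=p. \]
In particular, $\uy_n\neq0$ for large $n$. Among the functional relations for $\uy_n$ of degree at most $c_0$, choose a maximal $\Qbar(X)$-linearly independent family $B_1,\dotsc,B_j$, possibly empty. Put
\[ \Omega=\lambda_n\wedge\lambda_n^*\wedge B_1\wedge\dotsb\wedge B_j. \]
Its coordinates are polynomials of degree $O(1)$.

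Suppose that $\Omega=0$. By Cramer's rule, there is a linear dependence
\[ f\lambda_n+f^*\lambda_n^*+f_1B_1+\dotsb+f_jB_j=0 \]
whose coefficients are polynomials of degree $O(1)$. As the $B_i$ are independent, $f$ and $f^*$ are not both zero. Applying this row to $\uy_n$ gives $fa_n+f^*=0$, so $\deg a_n=O(1)$. Thus $\Omega\neq0$ when $\deg a_n>c$ and $c$ is large.

We take as exceptions the points $\xi$ at which $\Omega$, $q$ or $p(n,X)$ vanishes. There are $O(1)$ of them, and they include the finite poles of $a_n$. For any other $\xi$, put
\[ \ell=\lambda_n(\xi)-a_n(\xi)\lambda_n^*(\xi). \]
Then $\ell\,\uy_n(\xi)=0$, and
\[ \ell\wedge\lambda_n^*(\xi)\wedge B_1(\xi)\wedge\dotsb\wedge B_j(\xi)=\Omega(\xi)\neq0. \]
Every functional relation $B$ of degree at most $c_0$ satisfies $B\wedge B_1\wedge\dotsb\wedge B_j=0$. Hence $\ell$ is non-zero and is not the value at $\xi$ of any such $B$. By Proposition~\ref{bounded-lifting}, inequality \eqref{eq:large} fails. Finally,
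\[ h_1(\ell)\leq h(a_n(\xi))+O\bigl(h(\xi)+\log n\bigr). \]
For large $n$, the resulting term $O(c_0h(\xi)/n)$ is at most $\frac12h(\xi)$. This gives \eqref{eq:main}. \qed

\subsection{The exceptional zeros}

An exceptional zero of $a_n$ has only two possible causes: a singularity of the differential equation, or a drop in its order. The sequences $(X-n)X^n$ and $(X-2^n)X^n$ show that both occur.

\begin{theorem}\label{exceptions}
Let $(a_n)$ be a holonomic sequence in $\Qbar(X)$ which is not eventually zero. Let $\sum_{i=0}^rp_i(n,X)a_n^{(i)}=0$ be a differential equation for the sequence, of the least possible order. There is a constant $c$ such that, for each $n>c$, at least one of the following holds:
\begin{enumerate}[(i)]
\item every zero $\xi\in\Qbar$ of $a_n$ with $p_r(n,\xi)\neq0$ satisfies $h(\xi)\leq c\,(1+\hgt(a_n)/n)$;
\item $a_n$ satisfies a non-zero homogeneous linear differential equation of order less than $r$, whose coefficients are polynomials of degree at most $c$.
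\end{enumerate}
\end{theorem}

\begin{proof}
If $a_n=0$, then (ii) holds, so assume that $a_n\neq0$. Take $\cV_0$ to be the span of the $\partial^ia$, which has dimension $r$. Then $(a,\dotsc,\partial^{r-1}a)^t=\Pi\uy$ for some $\Pi\in\GL_r(k(X))$. Write the first row of $\Pi$ as $\lambda/p$, where $p$ and the entries of $\lambda$ lie in $\Qbar[\nu,X]$ and have no common factor in $k[X]$. For large $n$, their specialisations have no common zero.

Let $\xi$ be a zero of $a_n$ with $p_r(n,\xi)\neq0$. The roots of $q$ have bounded height, so we may assume that $q(\xi)\neq0$. The matrix $\Pi_n$ transforms the system $\Gamma_n$ into the companion system of the given equation, and $\xi$ is ordinary for both. Comparing fundamental matrices shows that $\Pi_n$ is regular and invertible at $\xi$. Hence $p(n,\xi)\neq0$ and $\ell=\lambda_n(\xi)\neq0$. Moreover $\ell\,\uy_n(\xi)=0$ and $h_1(\ell)=O(h(\xi)+\log n)$.

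If \eqref{eq:large} fails, we get the bound in~(i). If it holds, Proposition~\ref{bounded-lifting} gives a non-zero functional relation $B$ of bounded degree. Clearing denominators in $B\Pi_n^{-1}$ then gives~(ii).
\end{proof}

\subsection{Proof of Corollary~\ref{algebraic}}

We may assume that $f\neq0$. Let $F=\Qbar(C)$ and fix a non-constant $X\in F$. Then $h_C(P)\leq O(1+h(X(P)))$, and the fibres of $X$ have bounded size.

\subsubsection{The coefficients are holonomic}

We use the counting argument of Lipshitz \cite{Lip88}. Let $\vartheta=Z\,\partial/\partial Z$. The field $\Qbar(X,Z,f)$ is preserved by $\partial$ and $\vartheta$. Choose a basis $f_1=f,f_2,\dotsc,f_e$ of it over $\Qbar(X,Z)$. A linear dependence among $f,\vartheta f,\dotsc,\vartheta^ef$ gives the recurrence.

Let $\delta\in\Qbar[X,Z]$ be a common denominator for the coordinates of all the $\partial f_l$ and $\vartheta f_l$. By induction, for $i+j\leq m$ the coordinates of $\delta^m\partial^i\vartheta^jf$ are polynomials of degree $O(m)$ in $Z$. So these $\binom{m+2}2$ elements lie in a $\Qbar(X)$-space of dimension $O(m)$. For large $m$ we get a non-trivial relation $\sum c_{ij}(X)\partial^i\vartheta^jf=0$. Its coefficient of $Z^n$ is the differential equation $\sum c_{ij}(X)n^ja_n^{(i)}=0$.

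\subsubsection{Growth of the coefficients}

We recall Eisenstein's argument. Let $\Phi\in F[Z,W]$ be irreducible with $\Phi(Z,f)=0$. Choose $j$ greater than the order at $Z=0$ of $(\partial\Phi/\partial W)(Z,f)$, and write $f=\sum_{i\leq j}a_iZ^i+Z^j\tilde f$. Taylor expansion of $\Phi$ gives
\[ \tilde f=Z\,\Psi(Z,\tilde f) \]
for some $\Psi\in F[Z,W]$. Let $u_1,\dotsc,u_m$ be the coefficients of $\Psi$. Solving recursively, we see that for $n>j$ the function $a_n$ is a polynomial of degree at most $n$ in the $u_i$, with non-negative integer coefficients. The sum of these coefficients is at most $\exp O(n)$, because the solution of the same equation with all $u_i=1$ converges near $Z=0$.

Choose a non-zero $d\in\Qbar[X]$ such that the $du_i$ are integral over $\Qbar[X]$. For $n>j$, the function $d^na_n$ is then integral over $\Qbar[X]$, so its norm
\[ b_n=\mathrm N_{F/\Qbar(X)}(d^na_n) \]
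is a polynomial. The conjugates of $(a_n)$ satisfy the same equations as $(a_n)$. By Lemma~\ref{basic}, applied in a Galois closure of $F/\Qbar(X)$, the sequence $(b_n)$ is holonomic. In particular $\deg b_n=O(n)$.

Fix a number field over which all these data are defined. The $du_i$ satisfy monic equations over the polynomial ring. So there are numbers $\gamma_v\geq1$, almost all equal to $1$, which bound $\abs d_v$ and the $\abs{du_i}_v$ on the part of $C$ where $\abs X_v\leq1$. It follows that $\abs{b_n}_v\leq\gamma_v^{n[F:\Qbar(X)]}$ on the closed unit disc, up to a factor $\exp O(n)$ at the archimedean places. Cauchy's estimates now give $\hgt(b_n)=O(n)$.

\subsubsection{Conclusion}

Let $n>j$ and $a_n\neq0$, so that $b_n\neq0$. If $a_n(P)=0$ and $X(P)\neq\infty$, then $b_n(X(P))=0$. By Theorem~\ref{holonomic}, either $b_n$ has bounded degree, or all but boundedly many of its zeros have bounded height. Either case gives the conclusion for $a_n$. The finitely many $n\leq j$ are covered by enlarging $c$. \qed

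\section{Application to lines in tori}

\begin{proof}[Proof of Theorem~\ref{tori}]
There is a non-zero $b\in\ZZ^g$ with $\prod_i\bigl(c_i(1+a_i\xi)\bigr)^{b_i}=1$. Put
\[ y_1=\prod_{b_i>0}(1+a_iX)^{b_i},\qquad y_2=\prod_{b_i<0}(1+a_iX)^{-b_i},\qquad\ell=\Bigl(\prod_ic_i^{b_i},\,-1\Bigr). \]
Let $\uy=(y_1,y_2)^t$ and $d=\deg\uy$. Then $\ell\,\uy(\xi)=0$. Since $y_1$ and $y_2$ are coprime, every non-zero functional relation for $\uy$ has degree at least $d$.

The vector $\uy$ satisfies a diagonal system with $q=\prod_i(1+a_iX)$, so we may take $r=2$ and $s=g$. Since $\abs{b_i}\leq d$,
\[ h_1(\uy)\leq d\Bigl(\sum_ih(a_i)+\log2\Bigr)+\log2,\qquad h_1(\ell)\leq d\sum_ih(c_i)+\log2. \]
Also
\[ \theta\leq H+g\log2+2\log\bigl(8(g+1)\bigr)+1\leq48(g+1)(H+1), \]
so we may assume that $h(\xi)\geq\theta$. Theorem~\ref{lifting} then gives
\[ d\leq8(g+1)\Bigl(12+\frac{6d(H+\log2)+7\log2}{h(\xi)}\Bigr). \]
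We may replace $b$ by any positive multiple, so $d$ may be taken arbitrarily large. Dividing by $d$ and passing to the limit gives $h(\xi)\leq48(g+1)(H+\log2)$.
\end{proof}

\begin{thebibliography}{BMZ99}

\bibitem[AMZ17]{AMZ17} F. Amoroso, D. Masser and U. Zannier, \emph{Bounded height in pencils of finitely generated subgroups}, Duke Math. J. \textbf{166} (2017), 2599--2642.

\bibitem[And89]{And89} Y. Andr\'e, \emph{G-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem[Beu97]{Beu97} F. Beukers, \emph{On a sequence of polynomials}, J. Pure Appl. Algebra \textbf{117/118} (1997), 97--103.

\bibitem[Beu06]{Beu06} F. Beukers, \emph{A refined version of the Siegel--Shidlovskii theorem}, Ann. of Math. \textbf{163} (2006), 369--379.

\bibitem[BMZ99]{BMZ99} E. Bombieri, D. Masser and U. Zannier, \emph{Intersecting a curve with algebraic subgroups of multiplicative groups}, Int. Math. Res. Not. (1999), no.~20, 1119--1140.

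\bibitem[Bom81]{Bom81} E. Bombieri, \emph{On G-functions}, Recent progress in analytic number theory, vol.~2, Academic Press, 1981, 1--67.

\bibitem[CC85]{CC85} D. V. Chudnovsky and G. V. Chudnovsky, \emph{Applications of Pad\'e approximations to Diophantine inequalities in values of G-functions}, Lecture Notes in Math. 1135, Springer, 1985, 9--51.

\bibitem[DP99]{DP99} S. David and P. Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{28} (1999), 489--543.

\bibitem[For75]{For75} G. D. Forney, Jr., \emph{Minimal bases of rational vector spaces, with applications to multivariable linear systems}, SIAM J. Control \textbf{13} (1975), 493--520.

\bibitem[Hab10]{Hab10} P. Habegger, \emph{Weakly bounded height on modular curves}, Acta Math. Vietnam. \textbf{35} (2010), 43--69.

\bibitem[Hab17]{Hab17} P. Habegger, \emph{Effective height upper bounds on algebraic tori}, arXiv:1201.3255.

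\bibitem[Len99]{Len99} H. W. Lenstra, Jr., \emph{Finding small degree factors of lacunary polynomials}, Number theory in progress, vol.~1, de Gruyter, 1999, 267--276.

\bibitem[Lip88]{Lip88} L. Lipshitz, \emph{The diagonal of a D-finite power series is D-finite}, J. Algebra \textbf{113} (1988), 373--378.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Quaternionic division points on curves in the Siegel threefold}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Orr26]{Orr26} M. Orr, \emph{Explicit height bounds for G-functions and unlikely intersections with lines in tori}, arXiv:2607.09565.

\bibitem[Pap26]{Pap26} G. Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem[Sil83]{Sil83} J. H. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. \textbf{342} (1983), 197--211.

\bibitem[Zha95]{Zha95} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. \textbf{8} (1995), 187--221.

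\end{thebibliography}

\end{document}
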